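\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\ol}{\overline}

\title{Two dimensional singular media are determined\\ by local measurements at one frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Invisibility cloaks for the Helmholtz equation use material parameters that degenerate on an interface, and waves obey hidden, sometimes non-local, boundary conditions there. The uniqueness theorems for the inverse problem at a fixed frequency exclude such media.

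In this paper, we solve that problem in two dimensions with no assumption on the degeneration or on the boundary conditions. The parameters are real, anisotropic and merely measurable, and they are required to be nonsingular only on compact subsets of an unknown surface. We show that two such media with the same Green function on one small open set are related by a quasiconformal change of variables and a Liouville transformation, and that this relation continues until one of the media ends. It follows that every perfect planar cloak is, outside its singular set, a transformation of a part of the vacuum. It follows also that Cauchy data on an arbitrary boundary arc at two frequencies determine a surface together with a bounded measurable mass density and bulk modulus, up to a change of variables.
\end{abstract}

\section{Introduction}

Transformation optics hides a region by a change of variables that blows up a point to that region \cite{GLU,PSS}; see \cite{Le} for a related design. The resulting material parameters degenerate on the surface of the hidden region, and the equation alone does not say how waves behave there. In three dimensions, waves of finite energy satisfy a Neumann condition on the inner side of this surface \cite{GKLU}. In two dimensions, Lassas and Zhou \cite{LZ} and Nguyen \cite{Ng} found that the limit of approximate cloaks produces a non-local condition instead.

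These constructions raise a converse question. Suppose that the parameters may degenerate in any manner, and that waves may obey any condition on the singular set. What do measurements at one frequency still determine? In particular, does every cloak come from a change of variables?

The known answers in the plane are of two kinds. At zero frequency, Nachman \cite{Na} proved uniqueness for conductivities with two derivatives, and Astala and P\"aiv\"arinta \cite{AP} for bounded measurable ones. Astala, Lassas and P\"aiv\"arinta treated anisotropic conductivities and some partial data problems in simply connected domains \cite{ALP1}. In \cite{ALP2} they allowed degeneration under integrability conditions of exponential type, and located the borderlines of visibility and of cloaking. These proofs use exponentially growing solutions for all complex wave numbers, and such solutions need not exist at a non-zero frequency. The second kind of result allows a potential but needs a regular principal part. Here uniqueness is due to Bukhgeim \cite{Bu}, for local data to Imanuvilov, Uhlmann and Yamamoto \cite{IUY}, and on a known Riemann surface to Guillarmou and Tzou \cite{GT}. With full data, potentials in $L^p$ were treated for $p>4/3$ in \cite{BTW}, and recently for $p>1$ in \cite{CW,Fe}. In higher dimensions, recent preprints show that local data at zero frequency determine a smooth metric \cite{OA1}, while in three dimensions even full data fail to determine a bounded measurable conductivity \cite{OA2}.

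In this paper, we answer the above questions in two dimensions. We consider $\nabla\cdot\sigma\nabla+q$ on a connected surface $M$ without boundary. The coefficients are real and measurable. On compact sets, $\sigma$ is uniformly elliptic and $q$ belongs to $L^p$ for some $p>1$. One should think of $M$ as the part of a device that can be reached from the observer without crossing the singular set. We assume nothing about the topology of $M$, about the coefficients near its ends, or about the boundary conditions there. The data are the waves produced and observed in one small open set.

Our main result is Theorem \ref{thm:main}. It says that two media with the same data are related by a quasiconformal map and a Liouville transformation, and that the relation can stop only where one of the media ends. It has three consequences.
\begin{itemize}
\item Two arbitrarily anisotropic media with the same data are equivalent up to sets of zero capacity, if $\det\sigma$ is bounded above and below and the Dirichlet condition is imposed at the ends (Corollary \ref{cor:ends}). The standard cloak belongs to this class, and shows that such sets must be allowed.
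\item Every device that is invisible at one frequency is, outside its singular set, a transformation of an open subset of the vacuum. This holds whatever its contents and interface conditions are (Corollary \ref{cor:cloak}).
\item Cauchy data on any boundary arc determine a compact surface, a bounded measurable $\sigma$ and a real $q$ up to the natural gauge. Two frequencies remove the Liouville factor (Corollary \ref{cor:local}).
\end{itemize}

The proof is local, and this is why the frequency, the topology and the singular set play no role in it. Near a point on the edge of the region where the two media are already matched, we transfer the solutions of one equation to solutions of the other. The argument principle, with a new approximation theorem for solutions without zeros, shows that the transfer creates no zeros. We then prove an analogue of the Gleason--Kahane--\.Zelazko theorem \cite{Gl,KZ}, which forces such a transfer to be a change of variables.

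Several ideas are borrowed. Continuing an isometry by means of Green functions goes back to \cite{LU,LTU}; see also \cite{LLS}. A transfer of harmonic functions near the edge of the matched region appears for smooth metrics in \cite{OA1}, where it is analyzed by estimates that need smoothness. Our construction of it follows the duality method for quantitative Runge approximation \cite{RS}. The fixed point scheme in Lemma \ref{lem:runge} is modeled on approximate controllability for semilinear equations \cite{FPZ}. Lemma \ref{lem:gkz} uses the special solutions of \cite{AP}, and its count of zeros is taken from that paper.

The paper is arranged as follows. Section \ref{sec:media} recalls planar electrostatics and defines singular media. Section \ref{sec:zeros} contains the two results on solutions without zeros. In Section \ref{sec:main} we prove the main theorem and its consequences.

\section{Singular acoustic media}\label{sec:media}

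\subsection{Background: electrostatics in the plane}

Let $\sigma$ be a measurable, real symmetric, bounded and uniformly positive matrix function on a domain $D\subset\C$. By a solution we mean a real $u\in H^1_\loc$ with $\nabla\cdot\sigma\nabla u=0$. For a quasiconformal map $F$ we write
\[
F_*\sigma=\frac{DF\,\sigma\,DF^t}{|\det DF|}\circ F^{-1}.
\]
Composition with $F$ preserves $H^1_\loc$ and takes the energy of $F_*\sigma$ to that of $\sigma$. Also $\det F_*\sigma=(\det\sigma)\circ F^{-1}$. One can choose $F$ so that $F_*\sigma$ is scalar \cite{ALP1}.

We call $f=u+iv\in H^1_\loc$ \emph{$\sigma$-holomorphic} if $\nabla v$ is $\sigma\nabla u$ rotated by $\pi/2$. These functions form a real vector space containing the complex constants, and the notion is invariant under orientation preserving quasiconformal maps. On a disc, each solution $u$ is the real part of such an $f$, unique up to an imaginary constant. The oscillation of $f$ on a compact set is bounded by a multiple of $\|u\|_{L^2}$. For scalar $\sigma$ the condition reads
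\begin{equation}\label{beltrami}
\db f=\nu\,\ol{\p f},\qquad \nu=\frac{1-\sigma}{1+\sigma}.
\end{equation}

Every $\sigma$-holomorphic function is a holomorphic function composed with a $K$-quasiconformal map, where $K$ depends only on the ellipticity \cite{AIM}. Thus unique continuation and the argument principle hold. We need two quantitative versions of the former. If $O\subset D$ is open and non-empty and $X\subset D$ is compact, there are $C$, $\theta\in(0,1)$ and a compact $X'\subset D$ such that all solutions satisfy
\begin{equation}\label{three}
\|u\|_{H^1(X)}\le C\|u\|_{L^2(O)}^{\theta}\|u\|_{L^2(X')}^{1-\theta};
\end{equation}
see \cite{ARRV}. If $\gamma\subset B(z_0,s_0)$ is an arc ending at $z_0$ and $0<\theta'<1$, there is $s>0$ such that all bounded $\sigma$-holomorphic functions on $B(z_0,s_0)$ satisfy
\begin{equation}\label{two}
\sup_{B(z_0,s)}|f|\le\Big(\sup_\gamma|f|\Big)^{1-\theta'}\Big(\sup_{B(z_0,s_0)}|f|\Big)^{\theta'}.
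\end{equation}
For holomorphic $f$ this is the two constants theorem with Beurling's estimate for harmonic measure. The general case follows since the $K$-quasiconformal self-maps of a disc that fix its center, and their inverses, are equicontinuous.

We also use a theorem of Alessandrini and Nesi \cite{AN}: on a disc, the two solutions with boundary values $x_1$ and $x_2$ have linearly independent gradients almost everywhere.

The next statement collects results of \cite[Sections 4--7]{AP}; see also \cite[Chapter 18]{AIM}. We have replaced their $ik$ by $k$, and their solution for the coefficient $(\bar c/c)\nu$ is our $f_{k,c}/c$.

\begin{theorem}[Astala--P\"aiv\"arinta]\label{thm:AP}
Let $\sigma$ be scalar on $\C$ and equal to $1$ outside a disc. For $k,c\in\C$ there is a unique $\sigma$-holomorphic function with $e^{-kz}f_{k,c}(z)=c+O(1/z)$ at infinity. It has the form $f_{k,c}=c\,e^{k\Phi_{k,c}}$, where $\Phi_{k,c}=z+O(1/z)$ is a $K$-quasiconformal map of $\C$, conformal outside the disc. The quantity $\epsilon(k)=\sup_{z,c}|\Phi_{k,c}(z)-z|$ is bounded and tends to $0$ as $k\to\infty$. The function $u(z,k)$ defined by $\re f_{k,c}=\re(c\,u(\cdot,k))$ is continuous in $(z,k)$, and
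\begin{equation}\label{dbar}
\p_{\bar k}u(z,k)=\tau(k)\,\ol{u(z,k)},\qquad u(z,0)=1,
\end{equation}
where $\tau$ is bounded and independent of $z$.
\end{theorem}

Let $\tilde u$ be the corresponding function for $1/\sigma$. Since $-if$ is $(1/\sigma)$-holomorphic when $f$ is $\sigma$-holomorphic, we have
\begin{equation}\label{matrix}
f_{k,c}=\re(cu)+i\im(c\tilde u).
\end{equation}
The real linear map $c\mapsto f_{k,c}(z)$ is injective. Its determinant $\re(u\ol{\tilde u})$ is therefore positive, as it is for $k=0$. Thus $u\neq0$, and $u$ has a continuous logarithm $\delta(z,k)$ with $\delta(z,0)=0$ and $\delta-kz\to0$ as $z\to\infty$. It satisfies
\begin{equation}\label{delta}
|\delta(z,k)-kz|\le\pi+2|k|\epsilon(k).
\end{equation}
Indeed, a unit $c$ with $cu>0$ gives $|u|\le|f_{k,c}|$, and a unit $c$ for which $f_{k,c}(z)$ is real gives $|u|\ge|f_{k,c}|$. This controls $\re\delta$. Next, $u/f_{k,1}$ is never negative, for that would force $\re u=0$ and make the determinant negative. Hence $|\im(\delta-k\Phi_{k,1})|<\pi$.

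\subsection{The Helmholtz equation with singular parameters}

\begin{definition}
A \emph{medium} is a connected smooth surface $M$ without boundary, with a form given in charts by
\[
\E(u,v)=\int(\sigma\nabla u\cdot\nabla v-quv)\,dx.
\]
Here $\sigma$ is real, symmetric and positive, $\sigma,\sigma^{-1}\in L^\infty_\loc$, and $q\in L^p_\loc$ is real, with $p>1$. We put $\langle Lu,v\rangle=-\E(u,v)$. A \emph{Green operator} is a linear map $G:H^{-1}_c(M)\to H^1_\loc(M)$, acting on real distributions of compact support, such that
\[
LG\varphi=\varphi,\qquad\langle\varphi,G\psi\rangle=\langle\psi,G\varphi\rangle.
\]
\end{definition}

The acoustic equation $\lambda\nabla\cdot\sigma\nabla u+\omega^2u=0$ corresponds to $q=\omega^2/\lambda$. Any reciprocal boundary condition for which the problem is uniquely solvable, local or not, gives a Green operator. If the condition absorbs or radiates energy, we take the real part of the solution operator. A Green operator restricts to one on every subdomain, so singular interfaces and whatever lies behind them can simply be removed from $M$.

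By the closed graph theorem, $G$ is continuous on sources supported in a fixed compact set. Let $m$ be a source, let $\chi\in C_c^\infty$ equal $1$ near $\supp m$, and let $Lu=0$ near $\supp\chi$. Then
\begin{equation}\label{green}
\langle m,u\rangle=\langle L(\chi u),Gm\rangle,\qquad\supp L(\chi u)\subset\supp\nabla\chi.
\end{equation}

\begin{definition}
Let $U_j$ be open in the medium $M_j$, $j=1,2$. A \emph{gauge map} from $U_1$ onto $U_2$ consists of a locally quasiconformal homeomorphism $F:U_1\to U_2$, of either orientation, and a positive continuous function $w$ on $U_1$ with the following properties. We have $F_*(w^2\sigma_1)=\sigma_2$, the operator $Jv=w\cdot(v\circ F)$ is an isomorphism of $H^1_\loc(U_2)$ onto $H^1_\loc(U_1)$, and $\E_1(Jv,Jv')=\E_2(v,v')$ when $v'$ has compact support.
\end{definition}

The transpose $J^t$ takes sources in $U_1$ to sources in $U_2$, and $J^tL_1J=L_2$. Since $\det\sigma$ is independent of the chart,
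\begin{equation}\label{det}
w^4\det\sigma_1=(\det\sigma_2)\circ F.
\end{equation}

On a small enough disc, the solution of $Lw=0$ with boundary value $1$ is positive. Solutions belong to $W^{1,s}_\loc$ for some $s>2$ \cite{Me}. So for any positive solution $w$, the pair $({\rm Id},w)$ is a gauge map from $(\sigma,q)$ onto $(w^2\sigma,0)$. This is the Liouville transformation. In particular, $L$ has the unique continuation property.

For a non-empty open set $O\subset M$ and $x\in M$, let $e(x)$ be the functional $\varphi\mapsto G\varphi(x)$ on $C_c^\infty(O)$. For each $\varphi$ its value is continuous in $x$.

\begin{lemma}\label{lem:sep}
If $x\ne x'$, then $e(x)$ and $e(x')$ are linearly independent.
\end{lemma}

\begin{proof}
Suppose $ae(x)+a'e(x')=0$. Let $X$ be the union of two small disjoint closed discs around $x$ and $x'$, with $O\not\subset X$. By interior estimates there is $m\in L^2(X)$ with $\langle m,u\rangle=au(x)+a'u(x')$ for all solutions near $X$. By symmetry, $Gm=0$ in $O\setminus X$, and hence in the connected set $M\setminus X$. By \eqref{green}, $m$ annihilates all solutions near $X$. Taking a positive solution near one disc and $0$ near the other gives $a=a'=0$.
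\end{proof}

\section{Solutions without zeros}\label{sec:zeros}

In this section $\sigma$ is scalar on $\C$ and equal to $1$ outside a disc. Products and exponentials of $\sigma$-holomorphic functions are not $\sigma$-holomorphic. We show that two classical facts, whose usual proofs use these operations, remain true.

\subsection{Approximation by solutions without zeros}

\begin{lemma}\label{lem:runge}
Let $X$ be compact with connected complement. Let $h_0$ be continuous near $X$, with $e^{h_0}$ $\sigma$-holomorphic there. For every $\varepsilon>0$ there is a continuous function $h$ on $\C$ such that $e^h$ is $\sigma$-holomorphic and $|h-h_0|<\varepsilon$ on $X$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms, and put $\kappa=\|\nu\|_\infty$. Fix $p>2$ with $\kappa\|\mathcal S\|_{L^p\to L^p}<1$. After a cutoff, $h_0\in W^{1,p}(\C)$ has compact support, and $e^{h_0}$ solves \eqref{beltrami} in an open neighborhood $X'$ of $X$. Let $B$ be a disc containing $\ol{X'}$ and the supports of $\nu$ and $h_0$. Put $E(h)=e^{-2i\im h}$. For $h=h_0+\eta$, equation \eqref{beltrami} for $e^h$ becomes
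\begin{equation}\label{nonlinear}
\db\eta=\nu E(h_0+\eta)\,\ol{\p\eta}+N(\eta)+\alpha,
\end{equation}
where
\[
N(\eta)=\nu\big(E(h_0+\eta)-E(h_0)\big)\ol{\p h_0},\qquad
\alpha=\nu E(h_0)\ol{\p h_0}-\db h_0.
\]
Note that $\alpha=0$ in $X'$, and that $|N(\eta)|\le A\min(1,|\eta|)$ with $A=2|\p h_0|\in L^p$.

We first treat the complex linear equations
\begin{equation}\label{linear}
\db\eta-\mu\,\p\eta-a\eta=\alpha,\qquad|\mu|\le\kappa1_B,\quad|a|\le A.
\end{equation}
For $g\in L^p(B)$, the function $R_\mu g=\mathcal C(I-\mu\mathcal S)^{-1}g$ is the unique solution of $(\db-\mu\p)s=g$ that vanishes at infinity. Its $C^{1-2/p}$ norm is at most $C\|g\|_p$. Put
\[
\Phi=z+R_\mu\mu,\qquad s=R_\mu a,\qquad t=R_\mu(e^{-s}\alpha).
\]
For each polynomial $Q$, the function $\eta^*=e^s(t-Q\circ\Phi)$ solves \eqref{linear}.

The triples $(\Phi,s,t)$ form a precompact set in $C(\ol{2B})^3$. For each triple in its closure, $\Phi$ is the restriction of a quasiconformal map of $\C$, and $t\circ\Phi^{-1}$ is holomorphic in $\Phi(X')$. By Runge's theorem, some $Q$ gives $|\eta^*|<\varepsilon/2$ on $X$. This condition is open in the triple and convex in $Q$. A finite partition of unity thus provides a choice of $Q$ that is continuous in the triple and lies in the convex hull of finitely many polynomials.

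With this choice, $\eta^*$ is holomorphic outside $\ol B$ and has a pole of bounded order at infinity. Let $P^*(\mu,a)$ be its polynomial part, which is given by a Cauchy integral over $\p(2B)$. All these polynomials lie in a compact convex set $\mathcal P$ of finite dimension. The map $P^*$ is continuous when $\mu$ converges in measure and $a$ converges in $L^p$, since $(I-\mu\mathcal S)^{-1}$ then converges strongly.

Now fix a small $d>0$. Given $(P,g)\in\mathcal P\times C(\ol B)$, solve
\[
\xi=\nu E(h_0+g)\,\ol{(P'+\mathcal S\xi)}+N(g)+\alpha
\]
for $\xi\in L^p(B)$ by contraction, and put
\[
\eta=P+\mathcal C\xi,\qquad
\mu=\nu E(h_0+g)\frac{(\ol{\p\eta})^2}{|\p\eta|^2+d^2},\qquad
a=\frac{N(g)\,\bar g}{|g|^2+d^2}.
\]
The map $(P,g)\mapsto(P^*(\mu,a),\eta|_{\ol B})$ is continuous. Its range is precompact, because $\|\xi\|_p$ is bounded independently of $(P,g)$. By Schauder's theorem it has a fixed point.

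At the fixed point, $\eta$ solves \eqref{nonlinear}. It also solves \eqref{linear} with $\alpha$ replaced by $\alpha+r$, where $|r|\le d(1_B+A)$. The functions $\eta$ and $\eta^*$ have the same polynomial part, so $\eta-\eta^*=e^sR_\mu(e^{-s}r)$. Thus $|\eta-\eta^*|\le Cd$, with $C$ independent of $d$. For small $d$ we get $|\eta|<\varepsilon$ on $X$.
\end{proof}

\subsection{Functionals that create no zeros}

\begin{lemma}\label{lem:gkz}
Let $B$ be an open disc. Let $\ell$ be a real linear map from the $\sigma$-holomorphic functions on $B$ to $\C$, continuous for locally uniform convergence, with $\ell c=c$ for constants. Suppose that $\ell f\neq0$ whenever $f$ is $\sigma$-holomorphic and without zeros in $\C$. Then there is $\zeta\in B$ such that $\ell f=f(\zeta)$ for all $f$.
\end{lemma}

\begin{proof}
Since $\ell$ fixes constants, $\ell f=\ell_1(\re f)+i\ell_2(\im f)$. Here $\ell_1,\ell_2$ are continuous functionals on the solutions for $\sigma$ and $1/\sigma$, respectively. Each is given by a real $L^2$ function supported in a closed disc inside $B$. Put $b(k)=\ell_1u(\cdot,k)$ and $\tilde b(k)=\ell_2\tilde u(\cdot,k)$. By \eqref{matrix}, $\ell f_{k,c}=\re(cb)+i\im(c\tilde b)$, and this is non-zero for $c\ne0$. Since $b(0)=\tilde b(0)=1$, we get
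\begin{equation}\label{positive}
\re\big(b(k)\ol{\tilde b(k)}\big)>0\qquad\hbox{for all }k.
\end{equation}
So $b=e^\beta$, with $\beta$ continuous and $\beta(0)=0$.

\emph{The growth of $\beta$.} By \eqref{dbar} and \eqref{delta}, we have $\db\beta=\tau e^{-2i\im\beta}$ and $\re\beta\le C(1+|k|)$. On $|k|<2R$, the function $\beta$ differs from a holomorphic one by a Cauchy transform of size $O(R)$. The Borel--Carath\'eodory inequality then gives $|\beta|\le C(1+|k|)$. Hence the functions $\beta(tk)/t$, $t\ge1$, are bounded in $W^{1,4}_\loc$. Along a sequence $t_n\to\infty$ they converge locally uniformly to some $\beta_\infty\in W^{1,4}_\loc$, and $|\beta_\infty|\le C|k|$.

For $z\in\C$ and $c\in\R+i\pi\Z$, the function
\[
H_{z,c}(k)=\beta(k)-\delta(z,k)-c
\]
satisfies $|\db H_{z,c}|\le C|H_{z,c}|$, because $\delta(z,\cdot)$ and $\beta$ solve the same equation. By the similarity principle, $H_{z,c}$ either vanishes identically or has only isolated zeros, of positive index. So its winding number along any circle that avoids its zeros is non-negative.

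The sets $t_n^{-1}(\R+i\pi\Z)$ become dense in $\C$. By \eqref{delta}, the same sign condition therefore holds for $\beta_\infty(k)-zk-c$, for all $z,c\in\C$. Suppose that $\beta_\infty$ is differentiable at $k_0$ and $\db\beta_\infty(k_0)\neq0$. The choice $z=\p\beta_\infty(k_0)$, $c=\beta_\infty(k_0)-zk_0$ gives winding number $-1$ along small circles around $k_0$, which is impossible. As $\beta_\infty$ is differentiable almost everywhere, it is holomorphic. Thus $\beta_\infty(k)=\zeta k$ for some $\zeta\in\C$.

\emph{Counting zeros.} If $z\neq\zeta$, then $H_{z,0}$ has winding number $1$ along $|k|=t_n$ for large $n$. It vanishes at $k=0$, so it has no other zero. On the other hand, for fixed $k\ne0$ the map $z\mapsto\delta(z,k)$ is onto $\C$, by \eqref{delta} and Brouwer's theorem. Thus $\beta(k)=\delta(z,k)$ for some $z$, and this $z$ must be $\zeta$. We conclude that $\beta=\delta(\zeta,\cdot)$.

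In the same way, $\log\tilde b=\tilde\delta(\tilde\zeta,\cdot)$ for some $\tilde\zeta$, where $\tilde\delta=\log\tilde u$. By \eqref{positive} and \eqref{delta}, $\im k(\zeta-\tilde\zeta)=o(|k|)$. So $\tilde\zeta=\zeta$.

\emph{Passing to all solutions.} If $\zeta\in B$, let $X\subset B$ be a large concentric closed disc. Otherwise, let $X$ be the disjoint union of such a disc and a small closed disc around $\zeta$. Choose $m\in L^2(X)$ with $\langle m,u\rangle=\ell_1u-u(\zeta)$ for solutions $u$ near $X$. Then $m$ annihilates every $\re f_{k,c}$, including the constants. So $\nabla\cdot\sigma\nabla v=m$ has a solution in $\C$ with finite energy and $v(\infty)=0$.

Suppose that $v$ does not vanish near infinity. Then $2\p v=az^{-n-1}+O(z^{-n-2})$, with $a\ne0$ and $n\geq1$. Use Green's formula on a large circle and expand $e^{k\Phi_{k,c}}$ in powers of $k\Phi_{k,c}$. The powers below $n$ contribute nothing, so for $|c|=1$ and small $k$,
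\[
0=\langle m,\re f_{k,c}\rangle=\im\oint f_{k,c}\,2\p v\,dz=\frac{2\pi}{n!}\re(cak^n)+O(|k|^{n+1}),
\]
uniformly in $c$. This is false when $cak^n>0$ and $k$ is small. Hence $v=0$ outside $X$, by unique continuation, and $m$ annihilates all solutions near $X$. If $\zeta\notin B$, this fails for the solution that equals $1$ near $\zeta$ and $0$ near the other disc. Thus $\zeta\in B$ and $\ell_1u=u(\zeta)$. The same argument applies to $\ell_2$.
\end{proof}

\section{Determination of singular media from local measurements}\label{sec:main}

\subsection{Transfer of solutions between two media}

We first work in the following local situation.

\medskip\noindent
{\bf (H)} For $j=1,2$, $D_j$ is a planar domain with a uniformly elliptic $\sigma_j$, with $q_j=0$, and with a Green operator $G_j$. The conductivity $\sigma_1$ is scalar. The set $W\Subset D_1$ is an open disc, $z_1\in\p W$, and $F:\ol W\to D_2$ is continuous and injective, with $F(z_1)=z_2$. In $W$, the map $F$ is quasiconformal and orientation preserving, $F_*\sigma_1=\sigma_2$, and $G_1=JG_2J^t$, where $Jv=v\circ F$.
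\medskip

We write $B_j(r)=B(z_j,r)$ and fix a disc $O_1\Subset W$. Preimages under $F$ are taken in $\ol W$.

\begin{lemma}\label{lem:transfer}
Assume {\rm(H)}. For every small $r>0$ there is $s>0$ with $F^{-1}(B_2(s))\subset B_1(r)$ and the following property. For each $\sigma_1$-solution $u\in L^2(B_1(r))$ there is a unique $\sigma_2$-solution $Tu$ in $B_2(s)$ such that
\[
(Tu)\circ F=u\ \hbox{ on }F^{-1}(B_2(s)),\qquad\hbox{and}\qquad\sup_{B_2(s)}|Tu|\le C\|u\|_{L^2(B_1(r))}.
\]
The same holds with the two media interchanged. In the direction from $D_1$ to $D_2$ it holds also for $\sigma_1$- and $\sigma_2$-holomorphic functions.
\end{lemma}

\begin{proof}
Uniqueness, and hence linearity, follows from unique continuation. Let $\ol{B_1(r)}\subset D_1\setminus\ol{O_1}$ and $B'=B_1(r/2)$. Define the compact operator
\[
R:L^2(O_1)\to L^2(B'),\qquad R\varphi=G_1\varphi|_{B'}.
\]
Its adjoint is $R^*m=G_1m|_{O_1}$. Use \eqref{green} with a cutoff supported in $B_1(r)$, and apply \eqref{three} to $G_1m$ in $D_1\setminus\ol{B'}$. This gives
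\begin{equation}\label{interp}
|\langle m,u\rangle|\le C\|u\|\,\|R^*m\|^\theta\|m\|^{1-\theta},\qquad m\in L^2(B'),
\end{equation}
where $\|u\|=\|u\|_{L^2(B_1(r))}$. In particular, $u|_{B'}$ is orthogonal to $\ker R^*$. So $u|_{B'}=\sum_{n\geq0}u_n$, where $u_n$ is the spectral component corresponding to the singular values in $(2^{-n-1}\|R\|,2^{-n}\|R\|]$. Taking $m=u_n$ in \eqref{interp}, we get
\[
\|u_n\|\le C2^{-n\theta}\|u\|,\qquad u_n=R\varphi_n,\qquad\|\varphi_n\|\le C2^n\|u_n\|.
\]

Put $u_n'=G_2J^t\varphi_n$, so that $u_n'\circ F=u_n$ on $\ol W\cap B'$. Fix $s_0$ with $\ol{B_2(s_0)}\subset D_2\setminus F(\ol{O_1})$. Fix also an arc $\gamma\subset(W\cup\{z_1\})\cap B_1(r/4)$ ending at $z_1$, with $F(\gamma)\subset B_2(s_0)$. Complete $u_n$ and $u'_n$ to $\sigma_j$-holomorphic functions $f_n$ and $f_n'$ that are real at $z_1$ and $z_2$. Then $f_n'\circ F=f_n$ along $\gamma$. Hence
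\[
\sup_{F(\gamma)}|f_n'|\le C\|u_n\|,\qquad\sup_{B_2(s_0)}|f_n'|\le C2^n\|u_n\|.
\]
By \eqref{two} with $\theta'=\theta/2$, there is $s>0$ such that $|u_n'|\le C2^{-n\theta/2}\|u\|$ on $B_2(s)$ for all $n$. Decrease $s$ so that $F^{-1}(B_2(s))\subset B'$, and put $Tu=\sum u_n'$.

So far we have used neither that $\sigma_1$ is scalar, nor any property of $W$ except the existence of $\gamma$. So the media can be interchanged.

Finally, let $f$ be $\sigma_1$-holomorphic. Complete $T\re f$ to a $\sigma_2$-holomorphic function $Tf$ with $Tf(z_2)=f(z_1)$. For small $r'$, the set $W\cap B_1(r')$ is connected and is mapped into $B_2(s)$, so $(Tf)\circ F=f$ on it. It remains to decrease $s$ so that $F^{-1}(B_2(s))\subset B_1(r')$.
\end{proof}

By uniqueness, the operators $T$ obtained for different radii agree where they are both defined. They fix the constants.

\subsection{Continuation past the matched region}

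\begin{lemma}\label{lem:local}
Assume {\rm(H)}. There is a quasiconformal map $\widehat F$ of a disc around $z_1$ that agrees with $F$ in $W$ and satisfies $\widehat F_*\sigma_1=\sigma_2$.
\end{lemma}

\begin{proof}
Let $W''\subset W'\subset W$ be discs of strictly increasing radii, all tangent at $z_1$. Take $r$ so small that $\ol{B_1(3r)}\subset D_1\setminus\ol{O_1}$ and $W''\not\subset B_1(3r)$. Applying Lemma \ref{lem:transfer} three times, we find $s$, then $\rho<r$, and then $s_1<s$, such that
\begin{itemize}
\item $T$ takes solutions in $B_1(r)$ to solutions in $B_2(3s)$;
\item the reverse transfer $T'$ takes solutions in $B_2(s)$ to solutions in $B_1(\rho)$;
\item $T$ takes solutions in $B_1(\rho/2)$ to solutions in $B_2(s_1)$.
\end{itemize}
In particular, $F^{-1}(B_2(3s))\subset B_1(r)$ and $F(\ol W\cap B_1(\rho))\subset B_2(s)$. Consider the two discs with a keyhole removed,
\[
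X_0=\ol{B_1(r)}\setminus(B_1(\rho)\cup W'),\qquad X=\ol{B_1(2r)}\setminus(B_1(3\rho/4)\cup W'').
\]
The set $X_0$ lies in the interior of $X$. The compact sets $X$ and $\ol{B_1(\rho/2)}$ are disjoint, and their union has connected complement.

\emph{Step 1: away from the keyhole, $Tu$ is controlled by $u|_X$.} Let $Y$ be a compact subset of $B_2(3s)\setminus(\ol{B_2(s)}\cup F(\ol{W'}))$. We claim that all solutions in $B_1(3r)$ satisfy
\begin{equation}\label{keyhole}
\|Tu\|_{L^2(Y)}\le C_Y\sup_X|u|.
\end{equation}

Let $m\in L^2(Y)$. There is $m'\in L^2(B_1(r))$ with $\|m'\|\le C\|m\|$ and $\langle m',u\rangle=\langle m,Tu\rangle$ for all solutions $u\in L^2(B_1(r))$. If $\varphi$ is a source in $W\setminus\ol{B_1(r)}$, then $J^t\varphi$ is supported outside $B_2(3s)$. By the uniqueness of the transfer,
\begin{equation}\label{sources}
TG_1\varphi=G_2J^t\varphi\qquad\hbox{in }B_2(3s).
\end{equation}
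Therefore
\[
\langle\varphi,G_1m'\rangle=\langle m',G_1\varphi\rangle=\langle m,G_2J^t\varphi\rangle=\langle\varphi,(G_2m)\circ F\rangle.
\]
It follows that the three solutions
\[
G_1m'\ \hbox{ in }D_1\setminus\ol{B_1(r)},\qquad(G_2m)\circ F\ \hbox{ in }W',\qquad T'G_2m\ \hbox{ in }B_1(\rho)
\]
agree on the overlaps. They define a solution $v$ in $D_1\setminus X_0$, whose $H^1$ norm on each compact set is $O(\|m\|)$.

Let $\chi\in C_c^\infty(B_1(3r))$ equal $1$ near $\ol{B_1(r)}$. Let $\chi'$ be supported in the interior of $X$ and equal $1$ near $X_0$. Then $(\chi-\chi')u$ is compactly supported in the set where $v$ is a solution. So \eqref{green} gives
\[
\langle m,Tu\rangle=\langle L_1(\chi u),v\rangle=\langle L_1(\chi'u),v\rangle.
\]
By the Caccioppoli inequality, the right side is at most $C\|m\|\sup_X|u|$. This proves \eqref{keyhole}.

\emph{Step 2: the arg of $Tf$ on a circle.} Let $f=e^h$ be $\sigma_1$-holomorphic in $B_1(3r)$, with $h$ continuous and $|h|<\varepsilon$ on $X$. We claim that if $\varepsilon$ is small, independently of $f$, then $Tf$ has no zeros in $B_2(2s)$.

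Let $S=\p B_2(2s)$. This circle meets $F(W')$, and the compact set $S\setminus F(W)$ is disjoint from $F(\ol{W'})$. So $S\setminus F(W)$ is covered by finitely many disjoint closed arcs $I\subset S\setminus F(\ol{W'})$ with endpoints in $F(W)$. The preimages of these endpoints lie in $X_0$, so $Tf=1+O(\varepsilon)$ at the endpoints. Apply \eqref{keyhole} to $\re f-1$ in a neighborhood of $I$. It shows that the oscillation of $Tf$ on $I$ is $O(\varepsilon)$. Thus $Tf=1+O(\varepsilon)$ on $I$.

On the arcs $I$, take the principal logarithm of $Tf$. On the rest of $S$, which lies in $F(W)$, take the logarithm $h\circ F^{-1}$. Both are small at the endpoints, so they agree there. Hence $Tf$ has a continuous logarithm on $S$, and the claim follows from the argument principle.

\emph{Step 3: $T$ is a change of variables.} Extend $\sigma_1|_{B_1(3r)}$ by $1$ to $\C$, and let $f$ be $\sigma_1$-holomorphic and without zeros in $\C$. By Lemma \ref{lem:runge} there are $\sigma_1$-holomorphic functions $f_n=e^{h_n}$ with
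\[
h_n\to0\ \hbox{ uniformly on }X,\qquad h_n\to\log f\ \hbox{ uniformly on }\ol{B_1(\rho/2)}.
\]
By Step 2, $Tf_n$ has no zeros in $B_2(s_1)$ for large $n$. Also $Tf_n\to Tf$ uniformly on $B_2(s_1)$, and $Tf\not\equiv0$. By the argument principle, $Tf$ has no zeros in $B_2(s_1)$.

For each $y\in B_2(s_1)$, Lemma \ref{lem:gkz} now applies to $f\mapsto Tf(y)$. It gives $\zeta(y)\in B_1(3r)$ with
\[
Tf=f\circ\zeta\qquad\hbox{for all $\sigma_1$-holomorphic $f$ on }B_1(3r).
\]
For small $k\ne0$, the function $f_{k,1}$ is injective on $B_1(3r)$. So $\zeta=f_{k,1}^{-1}\circ Tf_{k,1}$ is quasiregular, and it equals $F^{-1}$ on $F(\ol W)\cap B_2(s_1)$. By \eqref{sources}, $G_2J^t\varphi=(G_1\varphi)\circ\zeta$ for all sources $\varphi$ in $O_1$. Lemma \ref{lem:sep}, applied in $D_2$ with the set $F(O_1)$, shows that $\zeta$ is injective. Thus $\zeta$ is quasiconformal.

Every $\sigma_1$-holomorphic function on $B_1(3r)$ is $\zeta_*\sigma_2$-holomorphic on the image of $\zeta$. Hence $(\zeta_*\sigma_2-\sigma_1)\nabla u=0$ there, for all solutions $u$ on $B_1(3r)$. By the theorem of Alessandrini and Nesi, $\zeta_*\sigma_2=\sigma_1$. We take $\widehat F=\zeta^{-1}$.
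\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $M_1,M_2$ be media with Green operators $G_1,G_2$. Suppose that they have a common non-empty connected open set $O$ on which their coefficients agree, and that
\[
G_1\varphi=G_2\varphi\quad\hbox{in }O,\qquad\hbox{for all }\varphi\in C_c^\infty(O).
\]
Then there are connected open sets $O\subset U_j\subset M_j$ and a gauge map $(F,w)$ from $U_1$ onto $U_2$ with the following properties.
\begin{enumerate}
\item[\rm(a)] On $O$ we have $F={\rm Id}$ and $w=1$, and on $U_1$ we have $G_1=JG_2J^t$.
\item[\rm(b)] The graph of $F$ is closed in $M_1\times M_2$. That is, if $x$ tends to a point of $\p U_1\subset M_1$, then $F(x)$ leaves every compact subset of $M_2$, and likewise for $F^{-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a disc $O'\Subset O$, and define the functionals $e_j(x)$ using sources in $O'$. Let $\mathcal R$ be the set of pairs $(x,y)\in M_1\times M_2$ for which $e_1(x)$ and $e_2(y)$ are linearly dependent. It is closed. By Lemma \ref{lem:sep}, each point of either surface occurs in at most one such pair.

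Consider the points of $M_1$ that have a neighborhood with a gauge map into $M_2$ satisfying
\begin{equation}\label{match}
e_1(x)=w(x)\,e_2(F(x)).
\end{equation}
They form an open set containing $O$. Let $U_1$ be its component containing $O$. Equation \eqref{match} determines $F(x)$ and $w(x)$. So the local maps patch to an injective one, which is a gauge map from $U_1$ onto an open set $U_2$.

The operator $G_1-JG_2J^t$ on $U_1$ is symmetric, and its values solve $L_1u=0$. For sources in $O$ they vanish on $O$, and hence on $U_1$. By symmetry, for all sources they vanish on $O$, and hence on $U_1$. This proves (a).

Suppose that (b) fails. Then there are $x_n\in U_1$ with $x_n\to x_0$ and $F(x_n)\to y_0$, where $(x_0,y_0)$ is not on the graph. As $(x_0,y_0)\in\mathcal R$, we have $x_0\notin U_1$ and $y_0\notin U_2$. Choose $\varphi_0\in C_c^\infty(O')$ such that $w_1=G_1\varphi_0$ is positive at $x_0$. Then $w_2=G_2\varphi_0$ is non-zero at $y_0$, and it is positive there by \eqref{match}. Choose coordinate discs $D_1\ni x_0$ and $D_2\ni y_0$ whose closures avoid $\ol{O'}$ and carry the positive solutions $w_1$ and $w_2$. Since $\mathcal R$ is closed, we may shrink $D_1$ so that
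\begin{equation}\label{nocross}
\mathcal R\cap(\ol{D_1}\times\p D_2)=\emptyset.
\end{equation}

On $D_j$, replace the medium by $(w_j^2\sigma_j,0)$ and the Green operator by $w_j^{-1}G_jw_j^{-1}$. Since $w_1=Jw_2$, the operator $J$ becomes $v\mapsto v\circ F$. On $D_1$, pass to a quasiconformal coordinate in which the conductivity is scalar.

For large $n$, the largest disc centered at $x_n$ and contained in $U_1$ has radius at most $|x_n-x_0|$. So it is relatively compact in $D_1$, and by \eqref{nocross} its image under $F$ lies in $D_2$. Its boundary contains a point $z_1\notin U_1$. Let $W$ be a smaller disc inside it, tangent at $z_1$. As $x\to z_1$ in $\ol W$, every limit point $z_2$ of $F(x)$ satisfies $(z_1,z_2)\in\mathcal R$. Thus $z_2$ is unique and lies in $D_2$, and $F$ extends to a continuous injective map on $\ol W$. After reflecting $D_2$ if necessary, (H) holds.

By Lemma \ref{lem:local}, $F|_W$ extends to a map $\widehat F$ near $z_1$. In terms of the original media, $\widehat F$ and $w_1/(w_2\circ\widehat F)$ form a gauge map. It satisfies \eqref{match} in $W$, and hence near $z_1$ by unique continuation. So $z_1\in U_1$, a contradiction.
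\end{proof}

One cannot expect $U_j=M_j$ in general, because a boundary condition may imitate a further medium. The condition of \cite{LZ} is an example. Take the unit disc with $\nabla^2+\kappa^2\omega^2$ and the condition $\kappa\p_ru+(-\p_\theta^2)^{1/2}u=0$, at a non-resonant frequency. Its Green operator is the restriction of that of the Riemann sphere with $(\sigma,q)=(\kappa^{-1}I,0)$ outside the disc; compare \cite{Ng}.

\subsection{Cloaks and local boundary data}

We call a medium \emph{regular} if $M$ is the interior of a compact surface with Lipschitz boundary, $\sigma$ is uniformly elliptic and $q\in L^p$ up to the boundary, and $G$ is the inverse of the Dirichlet problem. Then $G\varphi$ tends to $0$ at the boundary for smooth $\varphi$, by the boundary H\"older estimate.

For a general medium, we say that $G$ is of \emph{Dirichlet type} if for each $u=G\varphi$, $\varphi\in C_c^\infty$, there are compactly supported $u_n\in H^1$ with
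\[
u_n\to u\ \hbox{ in }L^2_\loc,\qquad\int_M\sigma\nabla(u_n-u)\cdot\nabla(u_n-u)\to0.
\]

\begin{corollary}\label{cor:ends}
In Theorem \ref{thm:main} the following hold, and likewise with the media interchanged.
\begin{enumerate}
\item[\rm(i)] If $M_1$ is regular, then $U_2=M_2$.
\item[\rm(ii)] If $G_2$ is of Dirichlet type and $\det\sigma_2$ is bounded above and below by positive constants, then $M_1\setminus U_1$ has zero capacity.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Suppose $F(x_n)\to y_0\in\p U_2$. By (b), $x_n$ tends to the boundary of $M_1$, so $e_1(x_n)\to0$. By \eqref{det}, $w(x_n)$ is bounded below. Then \eqref{match} gives $e_2(y_0)=0$, contrary to Lemma \ref{lem:sep}. So $\p U_2$ is empty.

(ii) Let $x_0\in\p U_1$. Choose $\varphi\in C_c^\infty(O')$ and a small disc $N\ni x_0$ with $G_1\varphi>0$ on $\ol N$. By \eqref{det}, $w$ is bounded above and below on $N\cap U_1$. So $u=G_2\varphi\ge c>0$ on $F(N\cap U_1)$. Take $u_n$ as in the definition, converging also almost everywhere. Let $\psi:\R\to[0,1]$ be smooth, with $\psi=0$ on $(-\infty,0]$ and $\psi=1$ on $[c/2,\infty)$.

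By (b), the function $g_n=\psi(u_n\circ F)$, extended by zero, vanishes near $N\setminus U_1$. Moreover,
\[
\int_N|\nabla g_n|^2\le C\int_{F(N\cap U_1)}\psi'(u_n)^2\,\sigma_2\nabla u_n\cdot\nabla u_n\to0,
\]
since $\psi'(u_n)\to0$ almost everywhere on this set. Also $g_n\to1$ almost everywhere in $N\cap U_1$. By the Poincar\'e inequality, $g_n\to1$ in $H^1(N)$, so $N\setminus U_1$ has zero capacity. In particular $N\subset\ol{U_1}$. Thus $\ol{U_1}$ is open and closed, $M_1\setminus U_1=\p U_1$, and the claim follows.
\end{proof}

Next, let $\Omega=B(0,3)$ and $O=\{2<|x|<3\}$. By the vacuum we mean $\nabla^2+\omega^2$ in $\Omega$ with its Dirichlet Green operator, where $\omega^2$ is not an eigenvalue.

\begin{corollary}\label{cor:cloak}
Let $O\subset M\subset\Omega$ be a medium that is invisible, in the sense that its coefficients and its Green operator agree on $O$ with those of the vacuum. Then there are a compact set $Z\subset\Omega$ and a gauge map from the vacuum in $\Omega\setminus Z$ onto all of $M$, equal to the identity on $O$.

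Suppose also that the Green operator of $M$ is of Dirichlet type, and that $\det\sigma$ is bounded above and below by positive constants. Then $Z$ has zero capacity. If in addition the hidden set $\Omega\setminus M$ has positive area, then $\int_M\tr\sigma=\infty$.
\end{corollary}

\begin{proof}
Apply Corollary \ref{cor:ends} with $M_1=\Omega$, $M_2=M$ and $Z=\Omega\setminus U_1$. Only the last claim needs proof. There are smooth $g_n$ that vanish near $Z$, equal $1$ for $|x|\ge5/2$, and satisfy $\|\nabla g_n\|_2\to0$. The functions $g_n'=g_n\circ F^{-1}$, extended by zero, vanish near $\Omega\setminus M$. By the Poincar\'e inequality for $1-g_n'$,
\[
|\Omega\setminus M|\le C\int|\nabla g_n'|\le C\Big(\int_M\sigma\nabla g_n'\cdot\nabla g_n'\Big)^{1/2}\Big(\int_M\frac{\tr\sigma}{\det\sigma}\Big)^{1/2}.
\]
The first integral on the right equals $\int w^2|\nabla g_n|^2$, which tends to $0$ by \eqref{det}.
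\end{proof}

For the cloak studied in \cite{LZ} we have $Z=\{0\}$, $w=1$, $\det\sigma=1$, and $\tr\sigma$ is comparable to $(|x|-1)^{-1}$. So that cloak lies just beyond integrability. At zero frequency, the same borderline appears in \cite{ALP2}.

Finally, consider two compact connected smooth surfaces with boundary. Suppose that they carry uniformly elliptic $\sigma_j$ and real $q_j\in L^p$, and let $M_j$ be their interiors. Let $\Gamma$ be a non-degenerate closed arc that belongs to both boundaries. Let $V_j$ consist of the functions in $H^1(M_j)$ that vanish on $\p M_j\setminus\Gamma$. The \emph{local Cauchy data} are the pairs formed by $u|_\Gamma$ and the flux $v|_\Gamma\mapsto\E_j(u,v)$, $v\in V_j$, where $u\in V_j$ solves $L_ju=0$.

\begin{corollary}\label{cor:local}
If the local Cauchy data coincide, there is a gauge map $(F,w)$ from $M_1$ onto $M_2$, with $F={\rm Id}$ and $w=1$ on the interior of $\Gamma$.

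If $q_j=\omega^2\rho_j$ with bounded measurable densities $\rho_j$, and the data coincide for two values of $\omega^2$, then $w=1$, $\sigma_2=F_*\sigma_1$ and $\rho_2\,dx=F_*(\rho_1\,dx)$. If, moreover, $M_1=M_2$ is a planar domain and the $\sigma_j$ are scalar, then $\sigma_1=\sigma_2$ and $\rho_1=\rho_2$.
\end{corollary}

\begin{proof}
Attach an open half-disc $O$ to both surfaces along $\Gamma$, and put $(\sigma,q)=(I,t)$ on it. For $t=i$, the Dirichlet problem on each enlarged surface is invertible. Indeed, a null solution vanishes on $O$, as one sees from the imaginary part of its energy, and hence it vanishes everywhere. By the analytic Fredholm theorem, we can choose a real $t$ for which all the problems under consideration are invertible.

Let $\varphi\in C_c^\infty(O)$. In $M_1$, replace $G_1\varphi$ by the solution in $M_2$ with the same Cauchy data. The result is $G_2\varphi$, so the Green operators agree on $O$. Theorem \ref{thm:main} and Corollary \ref{cor:ends}(i) give a gauge map between the enlarged surfaces that is the identity on $O$. This proves the first claim.

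Two frequencies give two gauge maps, $(F,w)$ and $(F',w')$. The map $F^{-1}\circ F'$ preserves the conformal structure of $\sigma_1$ and is the identity on $O$. So $F=F'$, and then $w=w'$ by \eqref{det}. Subtracting the two identities $\E_1(Jv,Jv')=\E_2(v,v')$, we see that $J$ preserves the forms $\int\rho_jvv'$ and $\int\sigma_j\nabla v\cdot\nabla v'$ separately. Thus $w=J1$ solves $\nabla\cdot\sigma_1\nabla w=0$. As $w=1$ on $O$, we have $w=1$ everywhere. In the scalar planar case, $F$ is holomorphic in $M_1$ and $F(z)-z$ tends to $0$ on a boundary arc, so $F={\rm Id}$.
\end{proof}

We close with the limits of these results. The argument principle requires real coefficients in $M$. Absorbing parts of a device must therefore be counted with its singular set, and we make no claim about recovering them. The restriction to two dimensions cannot be dropped, in view of the counterexample in \cite{OA2}.

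\end{document}
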